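\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maintechnical}{Main Technical Theorem}
\newtheorem*{normalform}{Normal Form Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{sublemma}{Sublemma}[lemma]
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Topological rigidity of non-uniformly expanding maps]
{Topological rigidity of generic non-uniformly expanding maps
in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

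\begin{abstract}
We show that in dimension at least two a $C^\infty$ generic
non-uniformly expanding map is determined by its topological dynamics,
provided that one of its fold points satisfies the Collet-Eckmann and
slow recurrence conditions. Any topological conjugacy to a smooth map
with a non-degenerate critical set is a $C^\infty$ diffeomorphism on an
open set of full measure. In particular non-uniform expansivity, the
absolutely continuous invariant measure and its Lyapunov exponents are
topological invariants. The result applies to generic Viana maps.
\end{abstract}
\maketitle

\section{Statement of results}

How much of the \emph{ergodic theory} of a smooth map is decided by its
\emph{topological} dynamics? Luzzatto and Wang \cite{LW} proved that an
interval map whose critical orbits satisfy an expansion condition and a
recurrence condition passes its non-uniform expansivity on to all
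conjugate maps. We study the same problem in dimension $d\geq 2$, and
find that much more is true there: generically, a single critical orbit
of this kind forces the conjugacy itself to be smooth.

Throughout, $M$ is a compact smooth manifold of dimension $d\geq2$,
possibly with boundary, and $\mathcal M$ is the Baire space of $C^\infty$
maps from $M$ to its interior, with the $C^\infty$ topology. We write
$\cC_f$ for the critical set of $f$. A \emph{fold} is an interior point
near which $f$ takes the form $(x_1,\dots,x_{d-1},x_d^2)$ in smooth charts
of the source and the target. Maps conjugate to $f$ are taken from the
class $\cS$ of smooth maps whose critical set is non-flat and has no
inflection points. This class is defined in section \ref{defs}. It
involves no assumption on the dynamics.

\subsection{Non-uniformly expanding maps}

\begin{definition}
An \emph{expanding measure} for $f$ is an ergodic absolutely continuous
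invariant probability measure $\mu$ such that $\log|\det Df|$ is
$\mu$-integrable and all $d$ Lyapunov exponents are positive. A map with
such a measure is \emph{non-uniformly expanding}.
\end{definition}

We consider one such measure at a time. We do not assume that there is a
dominated splitting, or that the exponents are distinct.

\subsection{Collet-Eckmann conditions}
Let $c$ be a critical point and $v=f(c)$. For an iterate $F=f^N$ put
$a_j=\log\|DF(F^j(v))^{-1}\|$. Following Alves, Bonatti and Viana
\cite{ABV}, we use the following versions of the Collet-Eckmann and slow
recurrence conditions: all the $a_j$ are finite, and
\begin{gather}
\limsup_{n\to\infty}\frac1n\sum_{0\leq j<n}a_j<0, \tag{CE}\\
\lim_{R\to\infty}\limsup_{n\to\infty}\frac1n
\sum_{\substack{0\leq j<n\\ a_j>R}}a_j=0. \tag{SR}
\end{gather}
For interval maps with non-flat critical points, and $N=1$, these are the
conditions used in \cite{LW}.

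\begin{definition}
A fold $c$ is \emph{good} for the expanding measure $\mu$ if CE and SR
hold for some $N$ and the $\omega$-limit set of $c$ is contained in
$\supp\mu$.
\end{definition}

By the ergodic theorem, $\mu$-almost every point has these properties in
place of $v$. The folds form a hypersurface, and we shall ask for just one
of its points to be good.

\subsection{Topological invariance of non-uniform expansivity}
Maps $f:M\to M$ and $g:\tilde M\to\tilde M$ are \emph{conjugate by $h$} if
$h$ is a homeomorphism and $h\circ f=g\circ h$. The question raised in
\cite{LW} makes sense in every dimension.
\begin{quote}
\emph{Must a map conjugate to a non-uniformly expanding map be
non-uniformly expanding?}
\end{quote}

\begin{theorem}\label{invariance}
There is a residual set $\cR\subset\mathcal M$ with the following
property. Suppose that $f\in\cR$ has an expanding measure $\mu$ with a
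good fold, and that $f$ is conjugate by $h$ to a map $g\in\cS$. Then
$h_*\mu$ is an expanding measure for $g$, with the same Lyapunov exponents
as $\mu$.
\end{theorem}

\subsection{The one-dimensional case}
For interval maps the answer to the question is negative in general
\cite{Bru}. The Collet-Eckmann condition is a topological invariant for
unimodal maps \cite{NP} but not for multimodal ones \cite{PRS}, and it
becomes one when combined with a recurrence condition \cite{LW,Li}.
Rivera-Letelier \cite{RL} showed, for topologically exact maps with
non-flat critical points and repelling cycles, that the existence of an
exponentially mixing absolutely continuous measure is a topological
property. The sign of the Lyapunov exponent of a non-atomic measure is
also preserved \cite{BL}.

These results construct a new absolutely continuous measure for $g$, which
in general is not $h_*\mu$. They could not do otherwise, since conjugacy
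classes of interval maps are large \cite{CvS} and multipliers vary along
them. Their proofs rest on the order structure of the interval and on the
Koebe principle. Neither is available when $d\geq2$.

\subsection{The Main Theorem}
Theorem \ref{invariance} is a consequence of the following rigidity
statement, in which $\cR$ is the same residual set.

\begin{maintheorem}
Suppose that $f\in\cR$ has an expanding measure $\mu$ with a good fold.
Then there is an open set $\Omega$, with $\mu(\Omega)=1$ and
$\overline\Omega=\supp\mu$, such that every conjugacy from $f$ to a map in
$\cS$ restricts to a $C^\infty$ diffeomorphism of $\Omega$ onto its image.
\end{maintheorem}

In particular the multipliers of every periodic orbit which meets $\Omega$
are topological invariants. No regularity of $h$ is assumed, $g$ need not
be close to $f$, and $g$ is not assumed to have even one hyperbolic
periodic orbit.

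The statement fails in dimension one, as just explained. It fails without
the fold, because uniformly expanding maps are structurally stable
\cite{Shu}. It also fails without some genericity: consider the products
of one post-critically finite quadratic map with two expanding circle maps
of the same degree and with different multipliers.

We stress that genericity is meant in the sense of Baire. We do not prove
that the conclusion holds on an open set of maps, or for almost every
parameter in a family. Nor do we know whether a generic map with an
expanding measure and folds in its support must have a good fold.

\subsection{Viana maps}
The standard open set of non-uniformly expanding maps with critical points
is due to Viana \cite{Via}. Take an integer $k\geq16$ and a parameter
$a_*<2$, close to $2$, for which the critical point of $x\mapsto a_*-x^2$
is strictly preperiodic. For small $\alpha>0$ the map
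\[
f_\alpha(\theta,x)=(k\theta,\ a_*+\alpha\sin2\pi\theta-x^2)
\]
sends a suitable annulus $M=S^1\times I$ into its interior. Let
$\mathcal N\subset\mathcal M$ be a sufficiently small $C^3$ neighbourhood
of $f_\alpha$. Every $f\in\mathcal N$ has two positive Lyapunov exponents
almost everywhere \cite{Via} and an absolutely continuous invariant
probability measure $\mu$ \cite{Alv}. By \cite[Theorem C]{AV}, $f$ is
ergodic for Lebesgue measure, and every non-empty open set has an iterate
equal to the attractor $\Lambda=\bigcap_n f^n(M)$. We shall check that
every $f\in\mathcal N$ has a good fold, and obtain

\begin{theorem}\label{viana}
Let $f\in\mathcal N\cap\cR$ be conjugate by $h$ to $g\in\cS$. Then $h$ is
a $C^\infty$ diffeomorphism on an open subset of $\Lambda$ whose
complement in $\Lambda$ lies in finitely many images of the critical
curve. Moreover $h_*\mu$ is an expanding measure for $g$ whose basin has
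full Lebesgue measure.
\end{theorem}

\subsection{Moduli and webs}
The idea that a tangency lets a conjugacy detect multipliers goes back to
Palis \cite{Pal}. Posthumus \cite{Pos} developed it for homoclinic
tangencies of surface diffeomorphisms, obtaining regularity along invariant
curves. Here the role of the tangency is played by a critical orbit which
almost lands on a repelling cycle. Maps whose critical orbits avoid the
non-wandering set can, by contrast, be structurally stable \cite{Ber}. For
uniformly expanding maps, smoothness of the conjugacy is known under
assumptions on periodic data \cite{SS,GRH}. In the Main Theorem the
equality of periodic data is a conclusion.

Our proof ends with a statement about webs. Call a subset of a manifold
\emph{algebraic of degree $D$ in a chart} if, in that chart, it is
contained in the zero set of a non-zero polynomial of degree at most $D$.

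\begin{maintechnical}
Let $h:U\to\tilde U$ be a homeomorphism between smooth manifolds of
dimension $d\geq2$. Let $u_0,\dots,u_d$ be smooth functions on $U$, any
$d$ of which have everywhere independent differentials. Suppose that there
are $D$ and smooth charts $\chi_0,\dots,\chi_d$, defined on $\tilde U$,
such that $h$ sends each level set of $u_i$ to a set which is algebraic of
degree $D$ in $\chi_i$. Then for every $r$ there is a non-empty open set
on which $h$ is a $C^r$ diffeomorphism.
\end{maintechnical}

The topological rigidity of webs is a classical theme, due to Dufour and
Nakai \cite{DJ,Nak}. There both webs are smooth and in general position.
We know nothing in advance about the transverse regularity of the image
foliations, or about their relative position. To gain regularity we borrow
an averaging device from the theory of functional equations \cite{Jar}.

\subsection{Overview of the paper}
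In section \ref{branches} we use $\mu$ to produce many contracting inverse
branches. In section \ref{sources} we find a periodic orbit which is
repelling for both $f$ and $g$. In section \ref{fast} we show that, for
generic $f$, images of the fold hypersurface pass extremely close to this
orbit and then spread out along any prescribed leaf of a certain
foliation. The same must happen for $g$. There the time spent near the
repelling orbit is so long that only a Taylor polynomial of the
hypersurface survives, so $h$ sends the leaves to algebraic sets (section
\ref{algebraic}). In section \ref{webs} we prove the Main Technical
Theorem, and in section \ref{proofs} we put the pieces together.

\subsection{Maps with a non-flat critical set}\label{defs}
The class $\cS$ consists of the $C^\infty$ maps $g$, from a compact smooth
manifold to its interior, with the following properties.
\begin{itemize}
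\item[(S1)] $g$ is not injective on any neighbourhood of a critical point.
\item[(S2)] There are $C,\ell>0$ with
$|\det Dg(y)|\geq C^{-1}\dist(y,\cC_g)^\ell$ for all $y$.
\item[(S3)] Near any point at which $g$ is topologically equivalent to a
fold, $\cC_g$ is a smooth hypersurface on which $g$ is an immersion.
\end{itemize}
Conditions (S1) and (S2) correspond to the absence of inflection points
and of flat critical points in \cite{LW}. The class contains every map
with only Morin singularities (folds, cusps, swallowtails and so on), and
such maps are open and dense when $d\leq3$. It also allows folds
$(x_1,\dots,x_{d-1},x_d^{2j})$ of any even order.

A periodic point is a \emph{source} if all its multipliers have modulus
greater than one. We shall use the following theorem of Sternberg
\cite{Ste}.

\begin{normalform}
A germ of $C^\infty$ diffeomorphism at a fixed point, whose eigenvalues
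have modulus less than one, is $C^\infty$ conjugate to a polynomial map
$Q$ containing only resonant monomials. If there are no resonances then
$Q$ is linear.
\end{normalform}

The iterates of $Q$ also contain only resonant monomials, of which there
are finitely many. Thus \emph{the degree of $Q^n$ is bounded independently
of $n$}.

\section{Inverse branches}\label{branches}

A \emph{branch of order $T\geq0$} is a smooth map $\Phi$, defined on an
open set or on a closed ball, with $f^T\circ\Phi=\mathrm{id}$. Two
branches of the same order on a connected domain either coincide or have
disjoint images. A \emph{regular preimage} of $p$ is a point $\Phi(p)$,
where $\Phi$ is a branch defined near $p$.

Suppose that $f$ is conjugate by $h$ to $g\in\cS$. If $x\notin\cC_f$ then
$g$ is injective near $h(x)$, so $h(x)\notin\cC_g$ by (S1). Hence
\[
\tilde\Phi=h\circ\Phi\circ h^{-1}
\]
is a smooth branch of $g$ whenever $\Phi$ is a branch of $f$. We use this
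notation throughout.

\subsection{Hyperbolic times}
The two lemmas in this section are versions of results in
\cite[Section 5]{ABV}. We include proofs of the statements that we need.
Fix $F=f^N$, let $a(x)=\log\|DF(x)^{-1}\|$, and choose $a_0'>0$ with
$a\geq-a_0'$. Given $\lambda,R>0$ put
\begin{equation}\label{b}
b=a+\lambda+\frac{4a_0'}{\lambda}\,a\,\mathbf 1_{\{a>R\}}.
\end{equation}
Call a backward orbit $x_0,x_{-1},\dots,x_{-n}$ of $F$ in $f(M)$
\emph{hyperbolic} if $\sum_{j=1}^kb(x_{-j})\leq0$ for all $1\leq k\leq n$.

\begin{lemma}\label{hyp}
There is $\delta=\delta(F,\lambda,R)>0$ such that for each hyperbolic
backward orbit there is a branch $\Phi$ of order $nN$ on $B(x_0,\delta)$
with $\Phi(x_0)=x_{-n}$ and $\|D\Phi\|\leq2e^{-\lambda n}$. Its Jacobian
varies by a factor at most $2$, and $\|DF^{-1}\|\leq2e^{a(x_{-k})}$ on the
image of $F^{n-k}\circ\Phi$ for $1\leq k\leq n$.
\end{lemma}

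\begin{proof}
The definition of $b$ gives
\[
\sum_{j=1}^ka(x_{-j})\leq-\lambda k
\quad\text{and}\quad a(x_{-k})\leq R+\lambda k/4.
\]
Put $E_k=e^{2R+\lambda k/2}$. The inverse of $F$ near $x_{-k}$ is defined
on the ball of radius $(CE_k)^{-1}$ about $x_{-k+1}$. At distance $\rho$
from the centre, the norm and the determinant of its derivative differ
from their values at the centre by a factor at most $\exp(CE_k\rho)$.
Inductively we apply this with $\rho=2\delta e^{-\lambda(k-1)}$. The
induction closes for small $\delta$, because $\sum_kE_ke^{-\lambda k}$
converges.
\end{proof}

\subsection{A ball with many preimages}
Let $\mu$ be an expanding measure and $X=\supp\mu$.

\begin{lemma}\label{ball}
There is an open ball $B_0\subset X$ such that every open set which meets
$X$ contains $\Phi(\overline{B_0})$ for branches $\Phi$ with arbitrarily
small derivative.
\end{lemma}

\begin{proof}
Choose $N$ with $\int a\,d\mu<0$, and then $\lambda$ and $R$ with
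$\int b\,d\mu<0$. Let $\hat\mu$ be the natural extension of $\mu$, a
measure on backward orbits $\hat x$ in $X$. By the maximal ergodic
theorem, the set of $\hat x$ whose $F$-past is hyperbolic for all $n$ has
positive measure. Choose a ball $B_0$ of radius $\delta/3$ such that the
subset $H$ of those $\hat x$ with $x_0\in B_0$ has positive measure. Lemma
\ref{hyp} gives branches $\Phi_{\hat x,n}$ on $\overline{B_0}$ for all
$\hat x\in H$ and all $n$. By ergodicity, almost every $\hat x\in H$
visits any given open set which meets $X$ infinitely often. So the
required branches are found among the maps $f^i\circ\Phi_{\hat x,n}$ with
$0\leq i<N$.

It remains to show that $B_0\subset X$. Otherwise $B_0\setminus X$
contains a ball $B'$. Let $U_n=\bigcup_{\hat x\in H}\Phi_{\hat x,n}(B_0)$.
Then $\mu(U_n)\geq\hat\mu(H)$, so $\Leb(U_n)$ is bounded away from zero by
absolute continuity. Since $f(X)\subset X$, the sets $\Phi_{\hat x,n}(B')$
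do not meet $X$. Distinct branches have disjoint images and bounded
distortion, so $\Leb(U_n\setminus X)$ is also bounded away from zero. This
is impossible, because $U_n$ lies within distance $O(e^{-\lambda n})$ of
the compact set $X$.
\end{proof}

A contracting branch which maps $\overline{B_0}$ into $B_0$ has a fixed
point, so $B_0$ contains sources. The regular preimages of any point of
$B_0$ are dense in $X$. We define
\[
\Omega=\bigcup_{n\geq0}f^n(B_0\setminus\cC_{f^n}).
\]
This is an open subset of $X$. Almost every backward orbit avoids $\cC_f$
and visits $B_0$, so $\mu(\Omega)=1$ and $\overline\Omega=X$.

\section{A common source}\label{sources}

A conjugacy may send a source to a neutral periodic point. We show that it
cannot do so for all sources. This section uses neither genericity nor
folds.

\begin{lemma}\label{common}
Suppose that $f$ is conjugate by $h$ to $g\in\cS$. Then there is a source
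$p\in B_0$ of $f$ such that $h(p)$ is a source of $g$.
\end{lemma}

Among the sources $p\in B_0$ of $f$, choose one for which the number of
multipliers of $q=h(p)$ of modulus greater than one is largest. Write this
number as $d-k$, and suppose for a contradiction that $k\geq1$. We shall
build a horseshoe for $g$ with an invariant field of $k$-dimensional
cones, and use volume to find a periodic point with one more expanding
multiplier.

In this section a \emph{branch} always means a map $\tilde\Phi$, where
$\Phi$ is a branch of $f$. Let $\Gamma$ be the branch which fixes $q$ and
whose order is the period of $q$. Take coordinates centred at $q$, and
split $\R^d=E^s\oplus E^c$ according to whether the eigenvalues of
$D\Gamma(q)$ have modulus $<1$ or $\geq1$. Thus $\dim E^c=k$. Put
\[
\cK_\kappa=\{v:|v^s|\leq\kappa|v^c|\}.
\]
For suitable norms there is $\theta<1$ such that every matrix
$\varepsilon$-close to $D\Gamma(q)$ maps $\cK_\kappa$ into
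$\cK_{\theta\kappa+C\varepsilon}$ for $\kappa\leq1$.

The map $\Gamma$ is conjugate to a contraction. So there is a small ball
$D\subset h(B_0)$ about $q$ such that $D_1=\bigcup_{n\geq0}\Gamma^n(D)$ is
small and $\Gamma^n\to q$ uniformly on $\overline D$. The difference
$\Gamma(x)-\Gamma(y)$ is the image of $x-y$ under the average of $D\Gamma$
along the segment $[x,y]$. This has two consequences. First, the open set
$Z=\{x\in D_1:|x^s|<|x^c|\}$ is mapped into itself by $\Gamma$. Second,
for each $\kappa>0$ and all large $L$,
\begin{equation}\label{thin}
x,y\in\overline D,\quad x-y\in\cK_1
\quad\Longrightarrow\quad \Gamma^L(x)-\Gamma^L(y)\in\cK_\kappa.
\end{equation}
The usual cone criterion, applied along forward orbits of $\Gamma$, gives
a continuous field $E^s(x)$ of $(d-k)$-planes on $D_1$ with $E^s(q)=E^s$.
Every $k$-plane transverse to $E^s(x)$ converges to $E^c$ under
$D\Gamma^n(x)$.

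\begin{sublemma}\label{loop}
There is a branch $\Psi$, defined near $q$, with $\Psi(q)\in Z\cap D$ and
$D\Psi(q)E^c\subset\cK_{1/4}$.
\end{sublemma}

\begin{proof}
Let $\omega_x$ be a continuous field of non-zero $k$-forms with kernel
$E^s(x)$, regarded as linear functionals on $\bigwedge^k\R^d$. For
$x\in D_1$, let $W(x)$ be the space of those $\xi\in\bigwedge^k\R^d$ such
that
\[
\omega_{\Psi(x)}\bigl(\textstyle\bigwedge^kD\Psi(x)\,\xi\bigr)=0
\]
for every branch $\Psi$ defined near $x$ with $\Psi(x)\in Z$. These spaces
have three properties.
\begin{enumerate}
\item If $x_n\to x$, $\xi_n\in W(x_n)$ and $\xi_n\to\xi$, then
$\xi\in W(x)$. This holds because $Z$ is open.
\item A branch $\Psi$ with $\Psi(x)\in D_1$ maps $W(x)$ injectively into
$W(\Psi(x))$.
\item If $x\in Z$ then $\omega_x$ vanishes on $W(x)$. To see this, use the
identity branch.
\end{enumerate}
Regular preimages of $p$ are dense in $B_0$, so some branch $\Psi_0$ has
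$\Psi_0(q)\in Z$. The points $\Gamma^n\Psi_0(q)$ lie in $Z$ and tend to
$q$. Take a limit of the images of $W(q)$ under $\Gamma^n\Psi_0$. It has
the same dimension as $W(q)$, and by (1)--(3) it lies in
$W(q)\cap\ker\omega_q$. Hence $\omega_q$ vanishes on $W(q)$.

It follows that the $k$-vector spanning $E^c$ is not in $W(q)$. So there
is a branch $\Psi$ with $\Psi(q)\in Z$ and with $D\Psi(q)E^c$ transverse
to $E^s(\Psi(q))$. Replace it by $\Gamma^n\Psi$ with $n$ large.
\end{proof}

For a matrix $T$, written in blocks with respect to $E^s\oplus E^c$, put
$J(T)=|\det T^{cc}|$.

\begin{sublemma}\label{cones}
If $T$ and $T'$ are invertible and map $\cK_1$ into $\cK_{1/2}$, then
\[
J(TT')\geq2^{-k}J(T)J(T')\quad\text{and}\quad
\|\textstyle\bigwedge^kT\|\leq CJ(T),
\]
where $C$ does not depend on $T$.
\end{sublemma}

\begin{proof}
No non-zero $v\in\cK_1$ has $(Tv)^c=0$. Hence $T^{cc}$ is invertible and
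$\|(T^{cc})^{-1}T^{cs}\|\leq1$. So if $P:E^c\to E^s$ has norm at most
$1/2$, then $|\det(T^{cc}+T^{cs}P)|$ lies between $2^{-k}J(T)$ and
$2^kJ(T)$. The lower bound, applied to the graph $T'E^c$, gives the first
inequality. The upper bound gives the second, since the graphs of finitely
many such $P$ span $\bigwedge^k\R^d$ and their images lie in $\cK_{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{common}]
Put $H_0=\Gamma^L$ and $H_1=\Psi\circ\Gamma^L$. For large $L$ they map
$\overline D$ into small neighbourhoods of $q$ and $\Psi(q)$, both
contained in $D$. By \eqref{thin} and Sublemma \ref{loop} we may assume
that, for $x,y\in\overline D$,
\begin{equation}\label{sep}
\begin{gathered}
H_1(x)-H_0(y)\in\cK_1\setminus\{0\},\\
x-y\in\cK_1\ \Longrightarrow\ H_i(x)-H_i(y)\in\cK_{1/2}.
\end{gathered}
\end{equation}
In particular $DH_i$ maps $\cK_1$ into $\cK_{1/2}$.

For a word $w$ in $\{0,1\}$ let $H_w$ be the corresponding composition.
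For large $L$ the branches of $f$ which correspond to $H_0$ and $H_1$ are
contractions of one ball containing $h^{-1}(\overline D)$. Therefore the
diameter of $H_w(\overline D)$ tends to zero uniformly as $|w|\to\infty$.
Also $H_w$ has a fixed point $x_w$, and $h^{-1}(x_w)$ is a source of $f$
in $B_0$. By the choice of $p$, at least $k$ eigenvalues of $DH_w(x_w)$
have modulus $\geq1$. Thus
\begin{equation}\label{atleast}
\|\textstyle\bigwedge^kDH_w(x_w)\|\geq1\quad\text{for every }w.
\end{equation}

By \eqref{sep}, the $2^n$ maps $x\mapsto H_w(x)^c$ with $|w|=n$ are
injective on the disc $D\cap E^c$ and have pairwise disjoint images.
Comparing $k$-dimensional volumes, we find a word $w$ of length $n$ and a
point $x\in D\cap E^c$ with $J(DH_w(x))\leq C2^{-n}$.

Take $n=lm$ and cut $w$ into $l$ blocks of length $m$. Let $T_1,\dots,T_l$
be the derivatives of these blocks along the orbit of $x$. By Sublemma
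\ref{cones},
\[
\prod_{j=1}^l\|\textstyle\bigwedge^kT_j\|\leq C\,(C2^k2^{-m})^l.
\]
Fix $m$ so that $C2^k2^{-m}\leq1/4$. The orbits of $x$ and $x_w$ under the
blocks approach each other uniformly. So, apart from a bounded number of
blocks, replacing $x$ by $x_w$ at most doubles each factor. Hence
$\|\bigwedge^kDH_w(x_w)\|\leq C'2^{-l}$, which contradicts \eqref{atleast}
for large $l$.
\end{proof}

\section{CE + SR implies fast approach to a source}\label{fast}

\subsection{The residual set}
For a source $p$ of period $\tau$, let $G$ be the local inverse of
$f^\tau$ at $p$ and let $A=DG(p)$. The first condition defining $\cR$ is
the following.
\begin{itemize}
\item[(R1)] At every source the $d$ eigenvalues of $A$ are
multiplicatively independent, and no coefficient of the characteristic
polynomial of $A$ vanishes.
\end{itemize}
The eigenvalues are then simple and non-resonant, and two of them have the
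same modulus only if they are complex conjugate. We always use coordinates
near $p$ in which $p=0$ and $G=A$. Let $\gamma$ be an eigenvalue of
largest modulus $\sigma<1$, and let $\pi\neq0$ be a complex valued linear
function with $\pi\circ A=\gamma\pi$. A \emph{homoclinic branch} is a
branch $\Psi$, defined near $p$, such that $\Psi(p)\neq p$ lies in this
coordinate neighbourhood. The second condition is the following.
\begin{itemize}
\item[(R2)] For every source $p$, homoclinic branch $\Psi$ and complex
eigenvector $e$ of $A$, we have $\pi(D\Psi(p)e)\neq0$.
\end{itemize}

Both conditions are generic. Each is a countable family of conditions on
finite orbits which persist under perturbation, and each of these is
locally open and dense. This is clear for (R1). For (R2), note that $\pi$
is the limit of $\gamma^{-n}\ell\circ G^n$ in any chart, where $\ell$ is
an eigencovector. So it depends continuously on $f$ in the $C^1$ topology
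as long as $\gamma$ stays simple and dominant. The point $z=\Psi(p)$ is
not periodic. Changing $Df(z)$ by a perturbation supported near $z$
multiplies $D\Psi(p)$ by an arbitrary matrix close to the identity, and
affects neither $A$ nor $d\pi(z)$.

Now fix a finite atlas. Let $\cB$ be the countable family of open
ellipsoids with rational coefficients whose closures lie in one of its
charts. Take integers $\tau,k\geq1$ and sets $B,K,V_1,\dots,V_s\in\cB$
with $V_i\subset B$. We define
\[
\cO=\cO(\tau,k,B,K,V_1,\dots,V_s)
\]
to be the set of maps $f$ with the following two properties.
\begin{enumerate}
\item $f^\tau$ embeds $\overline B$, and $\overline B\subset f^\tau(B)$.
Let $G:\overline B\to B$ be the resulting branch.
\item There are a branch $\Phi$ on $\overline B$ of some order $T\geq1$,
an integer $n\geq kT^2$, and folds $c_1,\dots,c_s\in K$ such that
\begin{equation}\label{approach}
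f(c_i)\in\Phi(G^n(V_i))\qquad(1\leq i\leq s).
\end{equation}
\end{enumerate}
Branches and folds persist under perturbation, so $\cO$ is open and its
boundary is nowhere dense. The third condition is the following.
\begin{itemize}
\item[(R3)] $f$ does not lie on the boundary of any of the countably many
sets $\cO$.
\end{itemize}
We let $\cR$ be the residual set of maps satisfying (R1), (R2) and (R3).

\subsection{Following a hyperplane}
Let $f\in\cR$, let $c$ be a good fold for $\mu$, and let $p\in B_0$ be a
source of period $\tau$. There are arbitrarily small $B\in\cB$ which
contain $p$ and satisfy property (1) above. We call them \emph{adapted}.

\begin{lemma}\label{follow}
For every sufficiently small adapted $B$ there is a non-zero linear
function $m$, the real part of a multiple of $\pi$, with the following
property. If $c\in K$, $k\geq1$, and the sets $V_1,\dots,V_s\subset B$ all
meet one hyperplane $\{m=\mathrm{const}\}$, then
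$f\in\cO(\tau,k,B,K,V_1,\dots,V_s)$.
\end{lemma}

The next statement is the only place where CE and SR are used.

\begin{sublemma}\label{connect}
There are regular preimages $y_j$ of $p$ and numbers $\rho_j\to0$ such
that the forward orbit of $y_j$ avoids $B(c,2\rho_j)$ and
\[
\rho_j^{-r}\dist(y_j,f(c))\to0\quad\text{for every }r.
\]
\end{sublemma}

\begin{proof}
Let $v=f(c)$, and let $F=f^N$ be as in CE and SR. These conditions allow
us to choose $\lambda$ and $R$ in \eqref{b} so that
$\sum_{i<n}b(F^i(v))\to-\infty$. Whenever this sum reaches a new minimum,
the backward orbit $F^n(v),\dots,v$ is hyperbolic. Let $\Phi_n$ be the
branch given by Lemma \ref{hyp}. Along a subsequence of these times,
$F^n(v)$ converges to a point of $X$. Fix a regular preimage $y$ of $p$
within $\delta/2$ of that point, and put $y_n=\Phi_n(y)$. Then
$\dist(y_n,v)\leq2\delta e^{-\lambda n}$.

By SR we have $\max_{i<n}a_i\leq o(n)$. So Lemma \ref{hyp} gives
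$\|DF(F^i(y_n))^{-1}\|\leq e^{o(n)}$ for $i<n$. The smallest singular
value of $Df(x)$ is $O(\dist(x,c))$. Hence the first $nN$ points of the
$f$-orbit of $y_n$ are at distance at least $e^{-o(n)}$ from $c$. The rest
of the orbit is that of $y$, a fixed finite set which does not contain
$c$. We may therefore take $\rho_n\to0$ with $\rho_n\geq e^{-o(n)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{follow}]
By (R3) it is enough to approximate $f$ by maps in $\cO$. Take $B$ so
small that $f^i(\overline B)$ avoids a fixed neighbourhood of $c$ for
$0\leq i\leq\tau$. Compose the germ of branch which sends $p$ to $y_j$
with a high power of $G$. This gives a branch $\Phi_j$ on $\overline B$,
of some order $T_j$, with $\Phi_j(p)=y_j$ and such that
$f^i\Phi_j(\overline B)$ avoids $B(c,\rho_j)$ for $0\leq i\leq T_j$. For
large $j$, both $G$ and $\Phi_j$ remain branches after any change of $f$
inside $B(c,\rho_j)$.

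Work in charts near $c$ and $v=f(c)$. Let $\beta$ be a bump function which
equals $1$ near the origin and has sufficiently small support. For an
affine map $L$ close to the identity put
\[
f_{j,L}(x)=f(x)+\beta\Bigl(\frac{x-c}{\rho_j}\Bigr)\bigl(L(f(x))-f(x)\bigr).
\]
Near $c$ this map equals $L\circ f$. If $L$ is the translation by $y_j-v$,
then $f_{j,L}\to f$ in $C^\infty$ by Sublemma \ref{connect}. Choose $L_j$
with $L_j(v)=y_j$, so close to this translation that still
$f_{j,L_j}\to f$. The folds of $f_{j,L_j}$ near $c$ have their values on a
hypersurface $\{\psi_j=0\}$ through $y_j$, where $d\psi_j\neq0$. Write
\[
d(\psi_j\circ\Phi_j)(p)=m_j+m_j',
\]
where $m_j$ is the real part of a multiple of $\pi$ and $m_j'$ belongs to
the eigenvalues of modulus less than $\sigma$. Adjusting the linear part
of $L_j$ slightly, we may assume that $m_j\neq0$. Pass to a subsequence
along which $m_j/|m_j|$ converges, and let $m$ be the limit.

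Now let $V_1,\dots,V_s$ meet the hyperplane $\{m(x-z)=0\}$, where
$z\in B$. For large $j$ the function $x\mapsto m_j(x-z)$ takes both signs
on each $V_i$. Fix such a $j$. Follow $L_j$ by the translation by
\[
t_n=\Phi_j(A^nz)-y_j,
\]
and call the resulting map $f_{j,n}$. As $n\to\infty$ it tends to
$f_{j,L_j}$. For large $n$, the point $\Phi_j(A^nx)$ is the value of a
fold of $f_{j,n}$ in $K$ whenever $x\in B$ is a zero of
\[
\psi_j\bigl(\Phi_j(A^nx)-t_n\bigr)=(m_j+m_j')A^n(x-z)+O(\sigma^{2n}).
\]
Let $n\to\infty$ along a sequence for which $(\gamma/\sigma)^n\to1$. After
division by $\sigma^n$, the function above converges uniformly to
$m_j(x-z)$. So for large $n$ it has a zero in each of the connected sets
$V_i$. We may also take $n\geq kT_j^2$, and then $f_{j,n}\in\cO$. These
maps come arbitrarily close to $f$.
\end{proof}

\section{Fast approach implies algebraic leaves}\label{algebraic}

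Let $f\in\cR$ have a good fold $c$ and be conjugate by $h$ to $g\in\cS$.
From now on $p$ is the source given by Lemma \ref{common}, and $q=h(p)$.
The Normal Form Theorem gives a chart $\chi$, centred at $q$, in which
$\tilde G$ is a polynomial map $Q$ whose iterates have bounded degree.
Choose an adapted $B\subset B_0$ so small that Lemma \ref{follow} applies
and $h(\overline B)$ lies in this chart. Let $m$ be the function given by
Lemma \ref{follow}, and put $\tilde B=h(B)$.

\begin{lemma}\label{alg}
There is $D$ such that, for every hyperplane $P=\{m=\mathrm{const}\}$, the
set $h(P\cap B)$ is algebraic of degree $D$ in the chart $\chi$.
\end{lemma}

We first show that the order of a branch controls its geometry on the side
of $g$. This is close in spirit to the use of separation times in
\cite{LW}. Fix $\rho>0$ with $B(q,2\rho)\subset\tilde B$.

\begin{sublemma}\label{bounds}
For every $r$ there is $C_r$ such that, if $\Phi$ is a branch on
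$\overline B$ of order $T\geq1$, then the $C^r$ norm of $\tilde\Phi$ on
$B(q,\rho)$ is at most $\exp(C_rT^2)$.
\end{sublemma}

\begin{proof}
Let $L>1$ be a Lipschitz constant for $g$. Take $y\in B(q,\rho)$ and
$0\leq i<T$, and put $y_i=g^i\tilde\Phi(y)$. The set
$g^i\tilde\Phi(\tilde B)$ is open and closed in $g^{-(T-i)}(\tilde B)$,
and it contains no critical point of $g$. The ball of radius $\rho L^{-T}$
about $y_i$ is connected and is mapped into $\tilde B$ by $g^{T-i}$. So it
lies in this set, and $\dist(y_i,\cC_g)\geq\rho L^{-T}$. By (S2) we get
$\|Dg(y_i)^{-1}\|\leq e^{CT}$. Hence the derivatives up to order $r$ of
the local inverse of $g$ at $g(y_i)$ are at most $e^{C_r'T}$. The map
$\tilde\Phi$ is a composition of $T$ such local inverses.
\end{proof}

\begin{proof}[Proof of Lemma \ref{alg}]
The map $g$ is not injective near the image under $h$ of a fold of $f$, so
that image is a critical point of $g$. By (S3), if $K\in\cB$ is a small
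enough neighbourhood of $c$, then the compact set
$\Sigma=h(f(\cC_f\cap\overline K))$ lies in a smooth embedded
hypersurface. Fix a smooth function $\psi$ on $\tilde M$ such that
$\psi=0$ and $d\psi\neq0$ on $\Sigma$.

There are constants $0<\sigma_1<\sigma_2<1$ such that, on $\chi(\tilde B)$
and for all $n$,
\[
|Q^n|+\|DQ^n\|\leq C\sigma_2^n
\quad\text{and}\quad\|(DQ^n)^{-1}\|\leq\sigma_1^{-n}.
\]
Fix $r$ with $\sigma_2^{r-1}<\sigma_1/2$, and let $D=r\sup_n\deg Q^n$.

Suppose that $P$ meets $B$. Given $k$, choose $V_1,\dots,V_s\subset B$ in
$\cB$, of diameter less than $1/k$, which all meet $P$ and whose union is
$1/k$-dense in $P\cap B$. By Lemma \ref{follow} there are $\Phi$, $T$ and
$n\geq kT^2$ as in \eqref{approach}. Put
$\varphi=\psi\circ\tilde\Phi\circ\chi^{-1}$. Then there are points
$\xi_i\in\chi h(V_i)$ with
\[
\varphi(Q^n(\xi_i))=0\qquad(1\leq i\leq s).
\]
Since $\|(D\tilde\Phi)^{-1}\|\leq L^T$ and $|d\psi|$ is bounded below on
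$\Sigma$, we also have
\[
\eta:=|d(\varphi\circ Q^n)(\xi_1)|\geq C^{-1}L^{-T}\sigma_1^n.
\]
Let $\varphi_0$ be the Taylor polynomial of $\varphi$ at the origin, of
degree $r-1$. For large $k$, Sublemma \ref{bounds} gives
\[
\|(\varphi-\varphi_0)\circ Q^n\|_{C^1(\chi(\tilde B))}
\leq e^{CT^2}\sigma_2^{(r-1)n}\leq\eta\,e^{C'T^2}2^{-n}.
\]
The last factor $e^{C'T^2}2^{-n}$ tends to zero as $k\to\infty$, because
$n\geq kT^2$.

Consider the polynomial $R_k=\eta^{-1}\varphi_0\circ Q^n$, of degree at
most $D$. Its gradient at $\xi_1$ has norm at least $1/2$, so the norm of
$R_k$ is bounded below. On the other hand $\max_i|R_k(\xi_i)|\to0$. Any
limit point of $R_k/\|R_k\|$ is therefore a non-zero polynomial which
vanishes on $\chi h(P\cap B)$.
\end{proof}

\section{Algebraic leaves imply smoothness}\label{webs}

We now prove the Main Technical Theorem. We may replace $U$ by any
non-empty open subset, and we shall do so a finite number of times. A
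\emph{leaf} of the $i$-th family is a set $h(\{u_i=t\})$, and $t$ is its
\emph{label}. We regard polynomials in the chart $\chi_i$ as functions on
$\tilde U$.

\subsection*{Step 1: equations for the leaves}
Fix $i$ and omit it from the notation. Say that a vector space of
polynomials \emph{serves} a non-empty open set $W\subset U$ if each set
$h(W\cap\{u=t\})$ is annihilated by a non-zero element of that space. Let
$D_0$ be the least integer such that the polynomials of degree $\leq D_0$
serve some open set. Among their subspaces which serve some open set,
choose one, $V$, of least dimension. Replace $U$ by a set which it serves.

Let $W\subset U$ be open. Consider the labels $t\in u(W)$ for which
$h(W\cap\{u=t\})$ is annihilated either by a non-zero polynomial of degree
$<D_0$ or by two independent elements of $V$. They form a closed subset of
$u(W)$, because $u$ is a submersion. This subset contains no interval.
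Otherwise some open set would be served by the polynomials of degree
$<D_0$, or by a hyperplane of $V$. Letting $W$ run through a countable
base, we find that all labels outside a meagre set are \emph{typical} in
the following sense: for every non-empty open piece of the leaf, the
annihilator in $V$ is a line, and no non-zero polynomial of degree $<D_0$
vanishes on the piece.

Let $t_0$ be typical, and let $R_{t_0}$ span the annihilator of its leaf.
The partial derivatives of $R_{t_0}$ have lower degree, so
$dR_{t_0}(y_0)\neq0$ at some point $y_0$ of the leaf. Choose a linear
functional $\nu$ on $V$ with $\nu(R_{t_0})=1$. For $t$ near $t_0$ the
annihilator of the leaf is still a line. It is spanned by an element $R_t$
with $\nu(R_t)=1$, which depends continuously on $t$.

In a small box about $y_0$, the set $\{R_t=0\}$ is a connected smooth
graph for $t$ near $t_0$. The leaf with label $t$ meets the box in a
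non-empty closed subset of this graph. By invariance of domain this subset
is also open, so it is the whole graph. After shrinking $U$ we therefore
have $dR_t\neq0$ and
\begin{equation}\label{equation}
R_t(h(x))=0\iff u(x)=t.
\end{equation}

We shall use the following remark repeatedly. Let $t_0$ be any typical
label. In any open piece of its leaf we can choose points $y_1,\dots,y_l$,
where $l=\dim V-1$, at which evaluation is an isomorphism
$\ker\nu\to\R^l$. We call them \emph{determining points}. If points $y_a'$
close to the $y_a$ all lie on the leaf with label $t$, then solving a
linear system gives
\begin{equation}\label{interp}
R_t=\mathcal I(y_1',\dots,y_l'),
\end{equation}
where $\mathcal I$ is a smooth function.

In particular, let $y_a'$ move on a short segment through $y_a$ which is
transverse to the leaves. The label is continuous and injective on this
segment, so $y_a'$ is a monotone function of $t$. By \eqref{interp},
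$t\mapsto R_t$ has bounded variation near $t_0$. We shrink $U$ so that
this holds for all labels.

Carrying out this construction for each $i$ in turn, we obtain families
$R_{i,t}$.

\subsection*{Step 2: general position}
Let $\theta_i(y)=dR_{i,t}(y)$, where $t$ is the label of the $i$-th leaf
through $y$. These are continuous nowhere vanishing $1$-forms. We claim
that, after shrinking $U$, any $d$ of them are independent. By induction
it is enough to rule out the following situation: on some open set the
forms $\theta_i$, $i\in I$, are independent, where $1\leq|I|<d$, and
$\theta_j$ lies in their span for some $j\notin I$.

Suppose that this happens. In the rest of this step, labels refer to the
$j$-th family, and $R_t=R_{j,t}$. Take a typical label $t_0$ and
determining points $y_1,\dots,y_l$ in the open set. The leaves of the
families $i\in I$ through $y_a$ intersect in a smooth manifold $N_a$ of
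positive dimension, on which $\theta_j$ vanishes. The function $u_j$ is a
submersion on $h^{-1}(N_a)$. So for any $\varepsilon>0$ there is a smooth
path in $N_a$, starting at $y_a$ and of length less than $\varepsilon$, on
which the label exceeds $t_0$ somewhere.

Let $t_1>t_0$ be a label reached by all $l$ paths. Let $t_*\in[t_0,t_1]$
maximize $\|R_t-R_{t_0}\|$, and call the maximum $\Delta$. By
\eqref{equation}, $\Delta>0$. Each path has a subpath $\zeta$ which starts
at label $t_0$, ends at a point $y_a'$ with label $t_*$, and has all its
labels in $[t_0,t_*]$. At a point of $\zeta$ with label $t$ we have
$dR_t(\dot\zeta)=0$, and so
\[
|dR_{t_0}(\dot\zeta)|=|d(R_{t_0}-R_t)(\dot\zeta)|\leq C\Delta|\dot\zeta|.
\]
Integrating gives $|R_{t_0}(y_a')|\leq C\Delta\varepsilon$, while
$R_{t_*}(y_a')=0$. Thus $R_{t_*}-R_{t_0}$ is $O(\Delta\varepsilon)$ at
$y_a'$, and hence also at $y_a$. This difference belongs to $\ker\nu$ and
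the points $y_a$ are determining. It follows that
$\Delta\leq C\Delta\varepsilon$, with $C$ independent of $\varepsilon$.
This is false for small $\varepsilon$, and the claim is proved.

We now apply the implicit function theorem to \eqref{equation}. After
shrinking $U$ again, there is for each $j$ a smooth function
$\mathcal H_j$ with
\begin{equation}\label{recover}
h(x)=\mathcal H_j\bigl((R_{i,u_i(x)})_{i\neq j}\bigr).
\end{equation}

\subsection*{Step 3: gaining derivatives}
Consider the sequence of regularity classes
\[
\text{bounded variation},\quad\text{Lipschitz},\quad C^1,\quad C^2,\ \dots
\]
Suppose that all the curves $t\mapsto R_{i,t}$ belong to one of these
classes. We show that, after shrinking $U$, they belong to the next one.
It is enough to treat one index $j$ at a time.

Take a typical label $t_0$ of the $j$-th family, and determining points
$y_a$. Near $h^{-1}(y_a)$ choose a smooth parametrization $x_a(t,w)$ of
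$U$ with $u_j(x_a(t,w))=t$, where $w$ ranges over a small ball in
$\R^{d-1}$. For $i\neq j$ put $s_{a,i}(t,w)=u_i(x_a(t,w))$. Then
$\partial_ws_{a,i}\neq0$, since $du_i$ and $du_j$ are independent. By
\eqref{interp} and \eqref{recover} there is a smooth function $\mathcal F$
such that, for $t$ near $t_0$ and \emph{all} small $w$,
\begin{equation}\label{functional}
R_{j,t}=\mathcal F\bigl((R_{i,s_{a,i}(t,w)})_{a,\ i\neq j}\bigr).
\end{equation}
We average this identity over $w$ against a smooth probability density
with small support. If $s$ is one of the functions $s_{a,i}$, we can use
it as one of the variables of integration. This shows that, for bounded
measurable $\phi$ and a kernel $\kappa$ with small support in $w$,
\begin{equation}\label{average}
t\mapsto\int\kappa(t,w)\,\phi(s(t,w))\,dw
\end{equation}
is continuous when $\kappa$ is continuous, and $C^1$ when $\kappa$ is
$C^1$.

Suppose that the curves have bounded variation. We have
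$|s(t,w)-s(t',w)|\leq C|t-t'|$, and the distribution of $s(t,\cdot)$ has
bounded density. So the average of $\|R_{i,s(t,w)}-R_{i,s(t',w)}\|$ is at
most a constant times $|t-t'|$ times the total variation of $R_i$. By
\eqref{functional}, $R_j$ is Lipschitz near $t_0$.

Suppose that the curves are Lipschitz. Then the chain rule applies to
\eqref{functional} at almost every $(t,w)$. So the derivative of $R_j$
agrees almost everywhere with a sum of terms \eqref{average}, in which
$\phi$ is the derivative of some $R_i$ and $\kappa$ is continuous. Hence
$R_j$ is $C^1$ near $t_0$.

Suppose finally that the curves are $C^k$, with $k\geq1$. Differentiate
\eqref{functional} $k$ times in $t$. The result is affine in the $k$-th
derivatives of the $R_i$. Its coefficients involve only derivatives of
lower order, and so are $C^1$. After averaging, the $k$-th derivative of
$R_j$ is a sum of terms \eqref{average} with $C^1$ kernels. Hence $R_j$ is
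$C^{k+1}$ near $t_0$.

After finitely many steps all the curves are $C^r$. By \eqref{recover},
$h$ is then $C^r$ on a non-empty open set. Its image is open, so by Sard's
theorem $Dh$ is invertible at some point of this set. This completes the
proof of the Main Technical Theorem. \qed

\section{Proofs of the theorems}\label{proofs}

\subsection{The Main Theorem}
We keep the notation of section \ref{algebraic}. Lemma \ref{alg} gives one
foliation with algebraic images, and a homoclinic orbit will give $d+1$ of
them. Regular preimages of $p$ are dense in $B$, so there is a homoclinic
branch $\Psi$ with $\Psi(p)\in B$.

We claim that, for some $l\geq0$, the covector $m'=mA^lD\Psi(p)$ vanishes
on no eigenvector $e$ of $A$. If $\gamma$ is real, this is (R2), with
$l=0$. Otherwise write $m=\operatorname{Re}(\zeta\pi)$. Then
\[
2m'(e)=\zeta\gamma^l\,\pi(D\Psi(p)e)
+\bar\zeta\bar\gamma^l\,\bar\pi(D\Psi(p)e).
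\]
The first term is non-zero by (R2), and $\gamma/\bar\gamma$ is not a root
of unity by (R1). So each of the $d$ eigendirections excludes at most one
value of $l$, and the claim follows.

The eigenvalues of $A$ are simple, so $m',m'A,\dots,m'A^{d-1}$ is a basis.
Up to a factor, the only linear relation among $m',m'A,\dots,m'A^d$ is
therefore the one given by the characteristic polynomial. All its
coefficients are non-zero by (R1). Hence any $d$ of these $d+1$ covectors
are independent.

For $0\leq i\leq d$ define, near $p$ and near $q$ respectively,
\[
u_i=m\circ G^l\circ\Psi\circ G^i,\qquad
\chi_i=\chi\circ\tilde G^l\circ\tilde\Psi\circ\tilde G^i.
\]
Then $du_i(p)=m'A^i$, and each $\chi_i$ is a smooth chart. By Lemma
\ref{alg}, the hypotheses of the Main Technical Theorem hold on a small
neighbourhood of $p$.

So for each $r$ there is a non-empty open set $W\subset B_0$ on which $h$
is a $C^r$ diffeomorphism. By Lemma \ref{ball} some branch maps $B_0$ into
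$W$. By the definition of $\Omega$, every $x\in\Omega$ then has a
neighbourhood which some branch $\Phi$, of order $T$ say, maps into $W$.
On this neighbourhood
\[
h=g^T\circ h\circ\Phi.
\]
Since $\tilde\Phi$ is a smooth branch, $g^T$ is a local diffeomorphism at
$h(\Phi(x))$. Thus $h$ is a local $C^r$ diffeomorphism at every point of
$\Omega$. As $r$ is arbitrary and $h$ is injective, the Main Theorem is
proved. \qed

\subsection{Theorem \ref{invariance}}
The measure $h_*\mu$ is invariant and ergodic. It is absolutely
continuous, because $\mu(\Omega)=1$ and $h|_\Omega$ is a diffeomorphism.
Whenever $x$ and $f^n(x)$ lie in $\Omega$ we have
\[
Dg^n(h(x))=Dh(f^n(x))\,Df^n(x)\,Dh(x)^{-1}.
\]
Almost every orbit returns infinitely often to some compact subset of
$\Omega$. Comparing the growth of exterior powers at these times shows
that the Lyapunov exponents of $\mu$ and $h_*\mu$ agree. In particular
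their sum is finite, so $\log|\det Dg|$ is integrable. \qed

\subsection{Theorem \ref{viana}}
Let $f\in\mathcal N$. Its critical set is a curve of folds, $C^1$ close to
$\{x=0\}$. The support of $\mu$ is forward invariant and contains $B_0$,
so it contains $\Lambda$, and hence every $\omega$-limit set. To obtain a
good fold we therefore only need one which satisfies CE and SR.

Let $x_0=0,x_1,x_2,\dots$ be the critical orbit of $x\mapsto a_*-x^2$. For
$j\geq1$ these points lie in a finite subset of $(-2,2)\setminus\{0\}$,
and they eventually form a repelling cycle. Lifting $\theta$ to $\R$, call
\[
\{(\theta,\ x_j+\alpha e(\theta)):|\theta-\theta_j|\leq1/2\}
\]
a \emph{curve of level $j$} if $e(\theta_j)=0$ and $|e'|\leq0.525$. We
claim that the image of such a curve contains a curve of level $j+1$.

Along the curve, the second coordinate of $f$ is
$x_{j+1}+\alpha\psi(\theta)$, where
\[
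\psi(\theta)=\sin2\pi\theta-2x_je(\theta)+o(1).
\]
The error is small in $C^1$ when $\alpha$ is small and $\mathcal N$ is
small relative to $\alpha$. On the interval $|\theta-\theta_j|\leq0.45$ we
have $|2x_je|\leq0.945$. On the same interval $\sin2\pi\theta$ takes
values above $0.95$ and below $-0.95$, since $\cos(\pi/10)>0.95$. So
$\psi$ has a zero in this interval. An arc of radius about $1/(2k)<0.05$
around this zero is mapped to a graph over an interval of length one. Its
slope, divided by $\alpha$, is at most $(2\pi+2.1)/16+o(1)<0.525$. This
proves the claim.

Since $x_0=0$, the same computation shows that the image of the critical
curve contains a curve of level $1$. Intersecting the resulting nested
arcs, we obtain a fold $c$ such that the second coordinate of $f^j(c)$ is
within $\alpha$ of $x_j$ for all $j\geq1$. Along its orbit
\[
\|Df(f^j(c))^{-1}\|=\frac{1+O(\alpha)}{|2x_j|}.
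\]
These numbers are bounded, which gives SR. Their geometric mean over the
repelling cycle is less than one, which gives CE. So $c$ is good.

Now let $f\in\mathcal N\cap\cR$, so that the Main Theorem and Theorem
\ref{invariance} apply. Choose $n$ with $f^n(B_0)=f^n(M)=\Lambda$. Every
point of $\Lambda$ which is not a critical value of $f^n$ belongs to
$\Omega$. This proves the first assertion.

Finally, $\cC_g=h(\cC_f)$ is a smooth curve, by (S1) and (S3). Hence
$h(\Lambda\setminus\Omega)$ has zero Lebesgue measure, and preimages under
$g$ of null sets are null. The basin of $\mu$ contains almost every point
of $\Omega$, so the basin of $h_*\mu$ contains almost every point of
$h(\Lambda)$. Since $g^n(\tilde M)=h(\Lambda)$, it contains almost every
point of $\tilde M$. \qed

\begin{thebibliography}{ABV00}

\bibitem[Alv00]{Alv} J. F. Alves, \emph{SRB measures for non-hyperbolic
systems with multidimensional expansion}, Ann. Sci. \'Ecole Norm. Sup.
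\textbf{33} (2000), 1--32.

\bibitem[ABV00]{ABV} J. F. Alves, C. Bonatti and M. Viana, \emph{SRB
measures for partially hyperbolic systems whose central direction is mostly
expanding}, Invent. Math. \textbf{140} (2000), 351--398.

\bibitem[AV02]{AV} J. F. Alves and M. Viana, \emph{Statistical stability
for robust classes of maps with non-uniform expansion}, Ergodic Theory
Dynam. Systems \textbf{22} (2002), 1--32.

\bibitem[Ber08]{Ber} P. Berger, \emph{Structural stability of
attractor-repellor endomorphisms with singularities}, arXiv:0809.0277.

\bibitem[Bru98]{Bru} H. Bruin, \emph{The existence of absolutely continuous
invariant measures is not a topological invariant for unimodal maps},
Ergodic Theory Dynam. Systems \textbf{18} (1998), 555--565.

\bibitem[BL06]{BL} H. Bruin and S. Luzzatto, \emph{Topological invariance
of the sign of the Lyapunov exponents in one-dimensional maps}, Proc. Amer.
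Math. Soc. \textbf{134} (2006), 265--272.

\bibitem[CvS23]{CvS} T. Clark and S. van Strien, \emph{Conjugacy classes of
real analytic one-dimensional maps are analytic connected manifolds},
arXiv:2304.00883.

\bibitem[DJ85]{DJ} J.-P. Dufour and P. Jean, \emph{Rigidity of webs and
families of hypersurfaces}, in Singularities and Dynamical Systems,
North-Holland, 1985.

\bibitem[GRH19]{GRH} A. Gogolev and F. Rodriguez Hertz, \emph{Smooth
rigidity for very non-algebraic expanding maps}, arXiv:1911.07751.

\bibitem[J\'ar05]{Jar} A. J\'arai, \emph{Regularity Properties of
Functional Equations in Several Variables}, Springer, 2005.

\bibitem[Li16]{Li} H. Li, \emph{Topological invariance of the
Collet-Eckmann condition for one-dimensional maps}, arXiv:1607.02010.

\bibitem[LW03]{LW} S. Luzzatto and L. Wang, \emph{Topological invariance of
generic non-uniformly expanding multimodal maps}, arXiv:math/0307030.

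\bibitem[Nak87]{Nak} I. Nakai, \emph{Topology of complex webs of
codimension one and geometry of projective space curves}, Topology
\textbf{26} (1987), 475--504.

\bibitem[NP98]{NP} T. Nowicki and F. Przytycki, \emph{Topological
invariance of the Collet-Eckmann property for $S$-unimodal maps}, Fund.
Math. \textbf{155} (1998), 33--43.

\bibitem[Pal78]{Pal} J. Palis, \emph{A differentiable invariant of
topological conjugacies and moduli of stability}, Ast\'erisque \textbf{51}
(1978), 335--346.

\bibitem[Pos89]{Pos} R. A. Posthumus, \emph{Homoclinic points and moduli},
Ergodic Theory Dynam. Systems \textbf{9} (1989), 389--398.

\bibitem[PRS03]{PRS} F. Przytycki, J. Rivera-Letelier and S. Smirnov,
\emph{Equivalence and topological invariance of conditions for non-uniform
hyperbolicity in the iteration of rational maps}, Invent. Math.
\textbf{151} (2003), 29--63.

\bibitem[RL12]{RL} J. Rivera-Letelier, \emph{Asymptotic expansion of smooth
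interval maps}, arXiv:1204.3071.

\bibitem[Shu69]{Shu} M. Shub, \emph{Endomorphisms of compact differentiable
manifolds}, Amer. J. Math. \textbf{91} (1969), 175--199.

\bibitem[SS85]{SS} M. Shub and D. Sullivan, \emph{Expanding endomorphisms
of the circle revisited}, Ergodic Theory Dynam. Systems \textbf{5} (1985),
285--289.

\bibitem[Ste57]{Ste} S. Sternberg, \emph{Local contractions and a theorem
of Poincar\'e}, Amer. J. Math. \textbf{79} (1957), 809--824.

\bibitem[Via97]{Via} M. Viana, \emph{Multidimensional nonhyperbolic
attractors}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{85} (1997),
63--96.

\end{thebibliography}

\end{document}
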